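# AN OPEN EMBEDDING THEOREM FOR STEIN BANACH MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We prove that every infinite dimensional closed complex submanifold of a pseudoconvex open subset of the Hilbert space $\ell_2$ is biholomorphic to a polynomially convex, hence pseudoconvex, open subset of $\ell_2$. This is the holomorphic counterpart of the open embedding theorem of Eells and Elworthy. More generally, if $X$ has a Schauder basis and is isomorphic to $X\oplus X$, then a Stein manifold modelled on $X$ is biholomorphic to an open subset of $X$ exactly when its tangent bundle is continuously trivial. The proof rests on an Andersén–Lempert theorem for such spaces, which we also establish.

## 1. INTRODUCTION.

Smooth Hilbert manifolds have global coordinates: Eells and Elworthy [EE] proved that a separable infinite dimensional one is diffeomorphic to an open subset of Hilbert space. This paper proves the holomorphic version of their theorem for Stein manifolds.

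The Koszul complex of [P1] was a step in extending sheaf theory from pseudoconvex open sets in a Banach space to their submanifolds, a program carried out in [P3] and [LP]. Starting from its results we show that the infinite dimensional submanifolds so treated in Hilbert space are themselves pseudoconvex open sets.

All Banach spaces are complex, and all polynomials are continuous. A submanifold is *split* if in suitable local coordinates it is a complemented linear subspace. By a *Stein Banach manifold* we mean a manifold biholomorphic to a closed split complex submanifold of a Banach space with a Schauder basis. Zerhusen [Z] proved that a pseudoconvex open subset of a space with an unconditional basis is of this kind. Hence so are its closed split submanifolds.

An open set is *polynomially convex* if it contains the polynomial hull of each of its compact subsets. Its finite dimensional sections are then pseudoconvex, and so is the set itself. A map to a group $\mathrm{GL}(Z)$ is *null homotopic* if it is homotopic to the constant map $1$.

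We rely on the following known results.

**Theorem 1.1.** (Lempert, Patyi) *Let $Y$ be a Banach space with a Schauder basis.*

(a) [L], [P4] *A locally upper bounded real function on a pseudoconvex open subset of $Y$ is strictly dominated by a continuous plurisubharmonic function.*

(b) [P3, Thm. 1.4(d),(f)]; see also [LP]. *A closed split submanifold $M\subset Y$ is the zero set of a holomorphic map from $Y$ to a Banach space. There is a holomorphic retraction $r:\Omega\to M$ of a pseudoconvex open neighborhood $\Omega$ of $M$.*

(c) [P2, Thm. 1.3(d)] *A continuously trivial holomorphic Banach vector bundle over a pseudoconvex open subset of $Y$ is holomorphically trivial.*

(In [P2] and [P3] plurisubharmonic domination appears as a hypothesis. Part (a) supplies it.)

Our main result is the following.

**Theorem 1.2.** *Let $X$ be an infinite dimensional Banach space that has a Schauder basis and is isomorphic to $X\oplus X$. For a Stein Banach manifold $M$ modelled on $X$ the following are equivalent.*

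(a) *The tangent bundle $TM$ is continuously trivial.*

(b) *$M$ is biholomorphic to an open subset of $X$.*

(c) *$M$ is biholomorphic to a polynomially convex open subset of $X$.*

For the classical spaces condition (a) is automatic.

**Theorem 1.3.** *Let $X$ be one of $\ell_p$, $L_p[0,1]$, where $1\le p<\infty$, $c_0$, or $C[0,1]$. Every Stein Banach manifold modelled on $X$ is biholomorphic to a polynomially convex open subset of $X$. In particular, this holds with $X=\ell_2$ for every closed complex submanifold of a pseudoconvex open subset of $\ell_2$ whose components are infinite dimensional.*

Theorem 1.1 and Kuiper's theorem [K] show that such a Hilbert manifold is holomorphically parallelizable. This is the closest earlier result that we know of. The conclusion of Theorem 1.3 appears to be new even when $M$ is a pseudoconvex open subset of $\ell_2$. In finite dimensions a torus minus a point shows that (a) does not imply (b) in Theorem 1.2. There one can ask only for an immersion; see [E].

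The main tool is a version of the theorems of Andersén–Lempert [AL] and Forstnerič–Rosay [FR]. No isotopy is assumed in it.

**Theorem 1.4.** *Let $X$ be as in Theorem 1.2, $K\subset X$ compact, and $g$ a biholomorphic map of a neighborhood of $K$ onto an open subset of $X$. Suppose that $K$ and $g(K)$ are polynomially convex, and that $dg:K\to\mathrm{GL}(X)$ is null homotopic. Then on some neighborhood of $K$ the map $g$ is a uniform limit of holomorphic automorphisms of $X$.*

To prove Theorem 1.2 we embed larger and larger pieces of $M$, and match consecutive embeddings by automorphisms of $X$. Since $M$ is not $\sigma$-compact, arbitrary neighborhoods of compact sets cannot serve as the pieces: near each point their thickness must stay bounded below. In §5 we show that the sets of an exhaustion like Lempert's in [L] can be contracted by holomorphic flows toward compact subsets of finite dimensional submanifolds of $M$. Near those compact sets Theorem 1.4 applies.

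Exhaustion by tubes about finite dimensional submanifolds is an idea from the smooth theory [EE]. Contractions were combined with automorphisms by Forstnerič and Wold [FW] to construct Runge tubes in finite dimensions.

## 2. POLYNOMIAL APPROXIMATION.

This section collects facts of Oka–Weil type. They are variants of known results (see [Mu] and [P2, §3]), and we prove them in the form needed later.

Write $B(x,\varepsilon)$ for an open ball, $B(\varepsilon)=B(0,\varepsilon)$, and $\|f\|_L=\sup_L\|f\|$. "Near $K$" means on some neighborhood of $K$. In a space with a Schauder basis, $\pi_N$ is the $N$th basis projection and $\varrho_N=1-\pi_N$. We use an equivalent norm in which all these projections have norm at most $1$. Then $\|\varrho_Nx\|$ decreases to $0$, uniformly on compact sets.

Two standard facts about a compact set $K$ will be used freely. A holomorphic map that is injective on $K$ and has invertible differential along $K$ is biholomorphic near $K$. A continuous map to $\mathrm{GL}(Z)$ that is defined near $K$ and null homotopic on $K$ is null homotopic near $K$.

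For a bounded subset $L$ of a Banach space $Y$, let $\mathcal P(L,Z)$ be the set of uniform limits on $L$ of polynomials $Y\to Z$. These maps are bounded and uniformly continuous. A composite of two such maps is again such a map.

The polynomial hull of a compact $K\subset Y$ is
$$\widehat K=\{y\in Y:|p(y)|\le\|p\|_K\text{ for all polynomials }p:Y\to\mathbb C\}.$$
It lies in the closed absolutely convex hull of $K$, so it is compact. By the Hahn–Banach theorem the defining inequality also holds for Banach space valued polynomials. We call $K$ polynomially convex if $K=\widehat K$.

**Proposition 2.1.** *Let $Y$ have a Schauder basis, and let $K\subset Y$ be compact.*

(a) *Every neighborhood of $\widehat K$ contains $\widehat{\pi_NK}$ for all large $N$.*

(b) *If $\Psi:Y\to\mathbb R$ is continuous and plurisubharmonic, then $\max_{\widehat K}\Psi=\max_K\Psi$.*

(c) *If $K=\widehat K$, $f\in\mathcal P(K,Z)$ is injective, and $f^{-1}\in\mathcal P(f(K),Y)$, then $f(K)$ is polynomially convex.*

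*Proof.* (a) Otherwise there are an open $O\supset\widehat K$, indices $N_i\to\infty$, and points $z_i\in\widehat{\pi_{N_i}K}\setminus O$. We have $z_i\in\pi_{N_i}\Gamma$, where $\Gamma$ is the closed absolutely convex hull of $K$. As $\Gamma$ is compact, we may assume that $z_i\to y\notin O$. But $|p(y)|\le\limsup\|p\|_{\pi_{N_i}K}=\|p\|_K$ for each polynomial $p$. Thus $y\in\widehat K$, a contradiction.

(b) If $y\in\widehat K$, then $\pi_Ny\in\widehat{\pi_NK}$. The finite dimensional case gives $\Psi(\pi_Ny)\le\max_{\pi_NK}\Psi$. Let $N\to\infty$.

(c) Let polynomials $p_n$ tend to $f^{-1}$ uniformly on $f(K)$, and let $\xi\in\widehat{f(K)}$. Then $p_n(\xi)$ is a Cauchy sequence; call its limit $y$. For a scalar polynomial $q$ we have $|q(y)|\le\lim\|q\circ p_n\|_{f(K)}=\|q\|_K$, so $y\in K$. In the same way $\|q(y)-\xi\|\le\|q-f\|_K$ for each polynomial $q:Y\to Z$. Letting $q\to f$ we get $\xi=f(y)$. This proves Proposition 2.1.

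**Proposition 2.2.** *Let $Y$ have a Schauder basis, and let $Z$ denote any Banach space.*

(a) *Let $D\subset\pi_NY$ be open, $C\subset D$ compact and polynomially convex, and $\gamma:D\to(0,\infty)$ continuous. A bounded holomorphic map*
$$f:\{y:\pi_Ny\in D,\ \|\varrho_Ny\|<2\gamma(\pi_Ny)\}\to Z$$
*is a uniform limit of polynomials on $\{y:\pi_Ny\in C,\ \|\varrho_Ny\|<\gamma(\pi_Ny)\}$.*

(b) *Every open neighborhood $O$ of a polynomially convex compact $K\subset Y$ contains a bounded open neighborhood $O'$ of $K$ such that all bounded holomorphic maps $O\to Z$ belong to $\mathcal P(O',Z)$.*

*Proof.* (a) Expand $f(z+w)=\sum_kf_k(z)(w)$ in homogeneous polynomials of $w\in\varrho_NY$. On the smaller set the $k$th term has norm at most $2^{-k}\sup\|f\|$. Each $f_k$ is a holomorphic map of $D$ to a Banach space of polynomials. By the Oka–Weil theorem it is a uniform limit on $C$ of polynomials in $z$.

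(b) Take $\varepsilon>0$ with $K+B(3\varepsilon)\subset O$. By Proposition 2.1(a) there is an $N$ such that $\|\varrho_N\|_K<\varepsilon$ and $\widehat{\pi_NK}$ lies in $D=\pi_NY\cap(K+B(\varepsilon))$. Let $C\subset D$ be a polynomially convex compact neighborhood of $\widehat{\pi_NK}$ in $\pi_NY$. By (a) we can take $O'=\{y:\pi_Ny\in\operatorname{int}C,\ \|\varrho_Ny\|<\varepsilon\}$. This proves Proposition 2.2.

In particular, a map that is holomorphic near a polynomially convex compact $K$ belongs to $\mathcal P(K,Z)$.

## 3. FLOWS AND AUTOMORPHISMS.

Here we approximate flows by automorphisms. From now on $X$ is as in Theorem 1.2.

Let $\mathcal G$ be the group of holomorphic automorphisms $\Phi$ of $X$ such that $\Phi$ and $\Phi^{-1}$ are bounded on bounded sets. On a bounded set each member of $\mathcal G$ is Lipschitz, has bounded differential, and is the uniform limit of its Taylor polynomials.

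For bounded maps $f,g$ of a set $L$ to $X$ we write $f\sim g$ *on* $L$ if for every $\varepsilon>0$ there are $\Phi,\Psi\in\mathcal G$ with
$$\|\Phi\circ f-g\|_L<\varepsilon,\qquad\|\Psi\circ g-f\|_L<\varepsilon.$$
This is an equivalence relation, and it is preserved by composing both sides on the right with any map. If $L\subset X$ and $f\sim\mathrm{id}$ on $L$, then $f$ is injective, $f\in\mathcal P(L,X)$, and $f^{-1}\in\mathcal P(f(L),X)$.

**Proposition 3.1.** *Every polynomial vector field $P:X\to X$ is a finite sum of polynomial vector fields whose flows $\mathbb C\times X\to X$ are entire and bounded on bounded sets.*

*Proof.* We may assume that $P$ is homogeneous of degree $d$. Write $X$ as the direct sum of $2d+2$ copies of itself. Expanding the multilinear form of $P$ writes $P$ as a finite sum of terms, each of which depends on at most $d$ summands and takes its values in one summand. Hence it suffices to treat a field
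$$(u,v)\mapsto(Q(u),0)\quad\text{on }X=W\oplus W,$$
where $Q:W\to W$ is a polynomial.

For $s\in\mathbb C$ let $P_s(u,v)=(sQ(u-sv),Q(u-sv))$. The function $u-sv$ is constant along $P_s$, so the flow of $P_s$ is $x\mapsto x+tP_s(x)$. As $P_s$ is a polynomial in $s$, Lagrange interpolation shows that
$$\frac{\partial P_s}{\partial s}\Big|_{s=0}(u,v)=(Q(u),-dQ(u)v)$$
is a linear combination of finitely many $P_s$. It remains to add the field $(0,dQ(u)v)$, whose flow is $(u,\exp(t\,dQ(u))v)$. This proves Proposition 3.1.

**Proposition 3.2.** *Let $O$ be a bounded open set in a Banach space $Y$. Let $V_t\in\mathcal P(O,Y)$ depend continuously on $t\in[0,T]$ in the sup norm. Suppose that for all $x$ in a set $L\subset O$ the solution $\varphi_t(x)$ of $\dot y=V_t(y)$, $y(0)=x$, exists on $[0,T]$ and stays at distance at least $\varepsilon>0$ from $Y\setminus O$. Then*

(a) *$\varphi_T\in\mathcal P(L,Y)$ and $\varphi_T^{-1}\in\mathcal P(\varphi_T(L),Y)$, and*

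(b) *if $Y=X$, then $\varphi_T\sim\mathrm{id}$ on $L$.*

*Proof.* The hypotheses also hold for $-V_{T-t}$ and $\varphi_T(L)$. So it suffices to approximate $\varphi_T$ uniformly on $L$, by polynomials in (a) and by members of $\mathcal G$ in (b).

By Cauchy's estimate the $V_t$ have a common Lipschitz constant $\Lambda$ on the balls $B(\varphi_t(x),\varepsilon/2)$. Approximate $V_t$ within $\eta$ on $O$ by a polynomial field that is piecewise constant in $t$. For small $\eta$, Gronwall's lemma shows that its trajectories from $L$ exist on $[0,T]$ and stay within $\eta Te^{\Lambda T}$ of the original ones. Uniform approximation is compatible with composition. We may therefore assume that $V_t=P$ is one polynomial field, whose trajectories from $L$ stay in a bounded set.

Suppose that maps $\Psi_s$ satisfy $\Psi_s(y)=y+sP(y)+O(s^2)$ as $s\to0$, uniformly on bounded sets. Put $s=T/n$, and let $e_k$ be the distance on $L$ between the $k$th iterate of $\Psi_s$ and $\varphi_{ks}$. As long as $e_k\le1$ we have
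$$e_{k+1}\le(1+\Lambda's)e_k+\Lambda's^2,$$
with $\Lambda'$ independent of $n$ and $k$. Hence the $n$th iterate of $\Psi_{T/n}$ tends to $\varphi_T$ uniformly on $L$.

For (a) take $\Psi_s=\mathrm{id}+sP$. For (b) let $\Psi_s\in\mathcal G$ be the composite of the time $s$ maps of the summands of $P$ in Proposition 3.1. This proves Proposition 3.2.

**Proposition 3.3.** *Let $K\subset X$ be compact and polynomially convex, and $O\supset K$ open. There is an $\eta>0$ such that every holomorphic $h:O\to X$ with $\|h-\mathrm{id}\|_O<\eta$ satisfies $h\sim\mathrm{id}$ near $K$.*

*Proof.* Choose $\varepsilon>0$ with $K+B(4\varepsilon)\subset O$. Apply Proposition 2.2(b) to $K+B(\varepsilon)$ to get $O'$. Take $0<\eta<\varepsilon/4$ with $K+B(3\eta)\subset O'$, and put $u=h-\mathrm{id}$.

Then $\|du\|\le1/4$ on $K+B(3\varepsilon)$. For $y\in K+B(\varepsilon)$ and $0\le t\le1$, the map $x\mapsto y-tu(x)$ is a contraction of $\overline{B(y,\varepsilon)}$. Its fixed point $k_t(y)$ is holomorphic in $y$ and uniformly Lipschitz in $t$. So $V_t=u\circ k_t$ is a continuous path in $\mathcal P(O',X)$.

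The trajectory of $x\in K+B(\eta)$ is $x+tu(x)$, and it stays at distance at least $\eta$ from $X\setminus O'$. Now Proposition 3.2(b) proves Proposition 3.3.

## 4. GERMS ALONG A COMPACT SET.

This section proves Theorem 1.4 in the form that $g\sim\mathrm{id}$ near $K$.

We use Bungart's Oka principle [B]: a null homotopic holomorphic map from a finite dimensional Stein manifold to $\mathrm{GL}(Z)$, with $Z$ a Banach space, is null homotopic through holomorphic maps. We also need the following standard fact.

**Proposition 4.1.** *The inclusion $b\mapsto1\oplus b$ of $\mathrm{GL}(\varrho_NX)$ in $\mathrm{GL}(X)$ is a homotopy equivalence.*

*Proof.* Let $E=\pi_NX$, and let $\mathcal M$ be the space of injective linear maps $E\to X$. A compact family in $\mathcal M$ can be deformed linearly to a family with values in some $\pi_mX$, and from there linearly to a fixed injection $E\to\varrho_mX$. So $\mathcal M$ is weakly contractible.

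Restriction to $E$ is a surjection $\mathrm{GL}(X)\to\mathcal M$ with local sections $u\mapsto T+(u-T|_E)\pi_N$. It is therefore a principal bundle. Its fiber consists of the operators $\begin{pmatrix}1&c\\0&b\end{pmatrix}$ and deformation retracts to $\mathrm{GL}(\varrho_NX)$. Thus our inclusion is a weak homotopy equivalence. Between metrizable Banach manifolds such a map is a homotopy equivalence [Pa]. This proves Proposition 4.1.

*Proof of Theorem 1.4.* We make three reductions and then linearize.

*Step 1. We may assume that $K\subset E=\pi_NX$ for some $N$.*

Choose a bounded open $O\supset K$ on which $g$ is biholomorphic, $g$ and $dg$ are bounded, and $dg$ is null homotopic. Apply Proposition 2.2(b) to $g(K)\subset g(O)$ to get $O'$. Take $N$ so large that $g^{-1}(O')$ contains $C=\widehat{\pi_NK}$ and all the segments $[x,\pi_Nx]$, $x\in K$. By Proposition 2.1(c) the set $g(C)$ is polynomially convex. So $C$ and $g$ satisfy the hypotheses of the theorem.

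Suppose that $g\sim\mathrm{id}$ on an open $W\supset C$. Let $\delta_t=\pi_N+e^{-t}\varrho_N\in\mathcal G$, and fix $T$ with $\delta_T(K)\subset W$. The curves $g(\delta_tx)$ are trajectories of the field $V(g(x))=-dg(x)\varrho_Nx$. This field is bounded on $g(O)$, so it lies in $\mathcal P(O',X)$. For $x$ near $K$ and $0\le t\le T$ these curves keep a fixed positive distance from $X\setminus O'$. By Proposition 3.2(b), near $K$ we have
$$g\sim g\circ\delta_T\sim\delta_T\sim\mathrm{id}.$$
Hence we may replace $K$ by $C$.

In the next two steps we replace $g$ by maps $h\circ g$, where $h\sim\mathrm{id}$ near $g(K)$, and $dh$ is invertible and null homotopic on $g(K)$. By Proposition 2.1(c) this preserves the hypotheses. It does not affect the conclusion, since $h\circ g\sim g$ near $K$.

*Step 2. We may also assume that for some $m\ge N$ we have $g(z)\in\pi_mX$ for $z\in E$ near $K$.*

Let $h_m(y)=y-\varrho_mg(\pi_Ng^{-1}(y))$. On a fixed neighborhood of $g(K)$ the points $g(\pi_Ng^{-1}(y))$ lie in a compact set, so $h_m\to\mathrm{id}$ uniformly there. By Proposition 3.3 and Cauchy's estimate, $h_m$ is an admissible $h$ for large $m$. Moreover $h_m(g(z))=\pi_mg(z)$ for $z\in E$ near $K$.

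*Step 3. We may also assume that $g(z)=z$ for $z\in E$ near $K$.*

We use the familiar device of passing through a graph by shears. Choose a linear isomorphism $\lambda:E\to(\pi_{m+N}-\pi_m)X$, and put $\mu=\lambda^{-1}(\pi_{m+N}-\pi_m)$. Define
$$\sigma_1(x)=x+\lambda\pi_Ng^{-1}(\pi_mx),\qquad\sigma_2(x)=x+\mu x-g(\mu x),\qquad\sigma_3(x)=x-\lambda\pi_Nx.$$
For $z\in E$ near $K$ these maps act in turn by
$$g(z)\mapsto g(z)+\lambda z\mapsto z+\lambda z\mapsto z.$$

Each $\sigma_i$ has the form $x+f(\ell x)$, where $\ell$ is linear of finite rank and $f$ takes values in $\ker\ell$. The image under $\ell$ of the relevant compact set is $g(K)$ or $K$, which is polynomially convex. Near that image $f$ is a uniform limit of polynomials $f_k$ with values in $\ker\ell$. The maps $x\pm f_k(\ell x)$ are mutually inverse members of $\mathcal G$. So $\sigma_i\sim\mathrm{id}$ near the relevant compact set. Also $d\sigma_i-1$ has square zero, so $d\sigma_i$ is invertible and null homotopic. Replace $g$ by $\sigma_3\circ\sigma_2\circ\sigma_1\circ g$.

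*Step 4. Linearization.*

Consider bounded holomorphic maps $g_t$, $0\le t\le1$, on a common neighborhood of $K$, continuous in $t$ in the sup norm. Suppose that each $g_t$ fixes $K$ pointwise and has invertible differential along $K$. Then $g_0\sim g_1$ near $K$. Indeed, for fixed $t$ Proposition 3.3 applies to $g_s\circ g_t^{-1}$ when $s$ is close to $t$, and $[0,1]$ is connected. It remains to join $g$ to the identity by finitely many such paths.

Write $x=z+w$ with $z\in E$ and $w\in\varrho_NX$. The first path is
$$g_t(z+w)=z+\frac{g(z+tw)-z}{t},\qquad g_0(z+w)=z+dg(z)w.$$
For $z$ near $K$ and $w$ small, this expression is holomorphic and uniformly bounded for $|t|<2$. So the path is continuous. Also $dg_t=dg$ along $K$.

Next write $dg(z)=\begin{pmatrix}1&c(z)\\0&b(z)\end{pmatrix}$ on $E\oplus\varrho_NX$. Scaling $c$ to zero joins $g_0$ to the map $z+w\mapsto z+b(z)w$.

Finally, $1\oplus b$ is null homotopic on $K$. By Proposition 4.1 so is $b$. Hence $b$ is null homotopic on a pseudoconvex neighborhood of $K$ in $E$. The Oka principle gives there a path $b_t$ of holomorphic maps to $\mathrm{GL}(\varrho_NX)$ from $b$ to $1$. The last path is $z+w\mapsto z+b_t(z)w$. This proves Theorem 1.4.

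## 5. EXHAUSTION.

This section exhausts a parallelizable Stein Banach manifold by open sets that holomorphic flows contract toward finite dimensional submanifolds.

Let $Y$ have a Schauder basis, and let $M\subset Y$ be a closed split submanifold modelled on $X$ with $TM$ continuously trivial. Take $r:\Omega\to M$ and a holomorphic map $q$ on $Y$ with $M=q^{-1}(0)$ from Theorem 1.1(b). Theorem 1.1(c), applied to $r^*TM$, gives a holomorphic family of isomorphisms $\theta(x):X\to T_xM\subset Y$, $x\in M$. Put $\omega(x)=\theta(x)^{-1}dr(x):Y\to X$, and extend $\theta,\omega$ to $\Omega$ by composing them with $r$. Then
$$\omega\theta=1\ \text{ on }\Omega,\qquad\theta\omega=dr\ \text{ on }M.\tag{5.1}$$

Let $L\subset U$ be bounded open subsets of $M$. We say that $L$ *contracts in* $U$ if there are a bounded open set $O$ in $Y$ with $L\subset O\subset\Omega$, a field $V\in\mathcal P(O,Y)$ tangent to $M$, and a polynomially convex compact $K\subset M\cap O$, with the following properties.

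(i) $r(O)\subset U$, and $f\circ r\in\mathcal P(O,Z)$ for every bounded holomorphic map $f$ of $U$ to a Banach space $Z$.

(ii) The trajectories $\varphi_t(x)$ of $V$, $x\in L$, exist for all $t\ge0$ and keep a fixed positive distance from $Y\setminus O$. As $t\to\infty$, $\operatorname{dist}(\varphi_t(x),K)\to0$ uniformly on $L$.

(iii) $K$ lies in a finite dimensional, locally closed, complex submanifold $A$ of $M$. There is an $n$ such that $T_aM=T_aA\oplus\theta(a)\varrho_nX$ for all $a\in A$.

For a continuous $\alpha:Y\to(0,1)$, $N\ge1$, and $R>0$, let
$$M_N\langle\alpha,R\rangle=\{x\in M:\|x\|<R,\ \|\varrho_Nx\|<\alpha(x)\}.$$
These open sets increase with $N$ and $R$, and their union is $M$.

**Proposition 5.1.** *For every continuous $\alpha:Y\to(0,1)$ there is a continuous $\beta:Y\to(0,1)$ such that $L=M_N\langle\beta,R\rangle$ contracts in $U=M_N\langle\alpha,R+3\rangle$ for all $N\ge1$ and $R>0$.*

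The essential point is that $\beta$ depends on neither $N$ nor $R$.

*Proof. Step 1. The choice of $\beta$.* For $a\in M$ choose $0<\varepsilon_a<10^{-3}$ so small that $B(a,3\varepsilon_a)\subset\Omega$, the norms of $\theta,\omega,d\omega,d^2r$ are at most $\varepsilon_a^{-1/3}$ on this ball, and $\|r(y)-z\|<\alpha(r(y))$ for all $y,z$ in it. Let $\Omega_1=\bigcup_aB(a,\varepsilon_a)$.

The function equal to $1-\log\|q\|$ off $\Omega_1$ and to $0$ on $\Omega_1$ is locally upper bounded on $Y$. Dominate it by a function $u$ as in Theorem 1.1(a), and put $\psi=u+\log\|q\|$. Then $\psi:Y\to[-\infty,\infty)$ is continuous and plurisubharmonic, $\psi=-\infty$ on $M$, and $\{\psi\le1\}\subset\Omega_1$.

For $z\in\Omega_1$ let $\varepsilon(z)=\sup\{\varepsilon_a:z\in B(a,\varepsilon_a)\}$. The function equal to $-\log\varepsilon$ on the closed set $\{\psi\le1\}$ and to $0$ elsewhere is locally upper bounded. Dominating it, we get a continuous $\gamma:Y\to(0,1)$ with $-\log\gamma$ plurisubharmonic and $\gamma<\varepsilon$ on $\{\psi\le1\}$.

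Put $\kappa=\gamma^{-1/3}$. Whenever $\psi(z)\le1$ and $y\in B(z,2\gamma(z))$, we have $y\in\Omega$ and
$$\begin{gathered}\|\theta(y)\|,\ \|\omega(y)\|,\ \|d\omega(y)\|,\ \|d^2r(y)\|\le\kappa(z),\\ \kappa(z)^2\gamma(z)<\tfrac1{10},\qquad\|r(y)-z\|<\alpha(r(y)).\end{gathered}\tag{5.2}$$

For $x\in Y$ let $3\tau(x)$ be the supremum of those $s\in(0,1]$ for which $\gamma>s$ on $B(x,s)$ and this ball lies in one of the open sets $\{\psi<0\}$, $Y\setminus M$. Then $\tau$ is positive and $\frac13$-Lipschitz, and
$$\psi<0\ \text{ and }\ \gamma\ge3\tau(x)\quad\text{on }B(x,3\tau(x)),\qquad x\in M.\tag{5.3}$$
Let $\beta=\tau^2/2$.

*Step 2. The set $O$.* Fix $N$ and $R$, and define
$$\begin{aligned}C&=\{z\in\pi_NY:\psi(z)\le0,\ \|z\|\le R+1\},\\ D&=\{z\in\pi_NY:\psi(z)<1,\ \|z\|<R+2\},\\ O&=\{y:\psi(\pi_Ny)<0,\ \|\pi_Ny\|<R+1,\ \|\varrho_Ny\|<\gamma(\pi_Ny)\},\\ O^+&=\{y:\pi_Ny\in D,\ \|\varrho_Ny\|<2\gamma(\pi_Ny)\}.\end{aligned}$$
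The compact set $C$ is defined by plurisubharmonic inequalities on $\pi_NY$, so it is polynomially convex. By Proposition 2.2(a), bounded holomorphic maps on $O^+$ are uniform limits of polynomials on $O$.

If $y\in O^+$ and $z=\pi_Ny$, then (5.2) gives
$$\|\varrho_Nr(y)\|\le\|r(y)-z\|<\alpha(r(y))<1.$$
So $r(O^+)\subset U$, and (i) follows.

Let $x\in L$ and $\|y-x\|<2\tau(x)$. As $\|\varrho_Nx\|<\tau(x)$, both $\|\pi_Ny-x\|$ and $\|\varrho_Ny\|$ are less than $3\tau(x)$. By (5.3),
$$y\in O\quad\text{and}\quad\kappa(\pi_Ny)\le\tau(x)^{-1/3}.\tag{5.4}$$
In particular $L\subset M\cap O\subset U$. Also $\tau(x)\ge\frac34\tau(\pi_Nx)$, and $\pi_NL$ is relatively compact. Hence $\inf_L\tau>0$.

*Step 3. The field $V$.* The set $\{\omega(z)e:z\in C,\ e\in\pi_NY,\ \|e\|\le1\}$ is compact in $X$. So there is an $n\ge1$ such that the basis projection $\varrho''$ of $X$ onto $X''=\varrho_nX$ satisfies
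$$\kappa(z)\,\|\varrho''\omega(z)\pi_N\|<\tfrac14,\qquad z\in C.$$
Define $G:O^+\to X''$ and $V:O^+\to Y$ by
$$G(y)=\varrho''\omega(\pi_Ny)\varrho_Ny,\qquad V(y)=-\theta(y)G(y).$$
As $\kappa$ is bounded on $D$, both maps are bounded. Thus $G\in\mathcal P(O,X'')$ and $V\in\mathcal P(O,Y)$. The field $V$ is tangent to $M$.

For $y\in O$, $z=\pi_Ny$, and $\xi\in Y$ we have
$$dG(y)\xi-\varrho''\omega(y)\xi=\varrho''(\omega(z)-\omega(y))\xi-\varrho''\omega(z)\pi_N\xi+\varrho''\big(d\omega(z)\pi_N\xi\big)\varrho_Ny.$$
Compose with $\theta(y)$, and use (5.1) and (5.2). This gives
$$\|dG(y)\theta(y)-\varrho''\|\le\tfrac1{10}+\tfrac14+\tfrac1{10}<\tfrac12,\qquad y\in O.\tag{5.5}$$

Let $x\in L$. As long as its trajectory stays in $B(x,2\tau(x))$, the function $g(t)=G(\varphi_t(x))$ satisfies $\|\dot g+g\|\le\frac12\|g\|$ by (5.5). Gronwall's lemma applied to $e^tg(t)$ gives $\|g(t)\|\le e^{-t/2}\|g(0)\|$. By (5.2) and (5.4),
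$$\Big\|\frac d{dt}\varphi_t(x)\Big\|\le\tau(x)^{-2/3}\beta(x)e^{-t/2}=\tfrac12\tau(x)^{4/3}e^{-t/2}.$$
So the trajectory has length at most $\tau(x)^{4/3}<\tau(x)$. It therefore exists for all $t\ge0$, stays in $M$, and keeps distance at least $\inf_L\tau$ from $Y\setminus O$. Moreover $\varphi_t$ converges uniformly on $L$ to a map $\varphi_\infty$. The closure $K_0$ of $\varphi_\infty(L)$ lies in
$$A=\{x\in M\cap O:G(x)=0\}.$$

*Step 4. The sets $A$ and $K$.* By (5.5), $dG(a)\theta(a)$ restricts to an automorphism of $X''$ for $a\in A$. So $A$ is an $n$-dimensional submanifold of $M$, and $T_aM=T_aA\oplus\theta(a)X''$.

We claim that $A$ is relatively compact in $Y$. Let $z\in C$ and $x,x'\in M\cap B(z,2\gamma(z))$. Apply Taylor's formula to $x'-x=r(x')-r(x)$, and use $dr(x)=\theta(x)\omega(x)$ and (5.2). With $\kappa,\gamma$ evaluated at $z$ we get
$$\|x'-x\|\le\kappa\|\omega(z)(x'-x)\|+(2\kappa^2\gamma+2\kappa\gamma)\|x'-x\|.$$
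Hence
$$\|x'-x\|\le2\kappa\|\omega(z)(x'-x)\|.\tag{5.6}$$
Now let $x_k\in A$ and $z_k=\pi_Nx_k$. The vectors $\omega(z_k)\varrho_Nx_k$ are bounded, and they lie in $\pi_nX$ because $G(x_k)=0$. Pass to a subsequence along which they converge and $z_k\to z\in C$. Then $\omega(z)x_k$ converges, and $x_k\in B(z,2\gamma(z))$ for large $k$. By (5.6) the sequence $x_k$ is Cauchy, which proves the claim.

Thus $K_0$ is compact. Let $K=\widehat{K_0}$. We have $O=\{\Psi<0\}$ for the continuous plurisubharmonic function
$$\Psi(y)=\max\{\psi(\pi_Ny),\ \|\pi_Ny\|-R-1,\ \log\|\varrho_Ny\|-\log\gamma(\pi_Ny)\}.$$
So $K\subset O$ by Proposition 2.1(b). The maps $r-\mathrm{id}$ and $G$ are uniform limits of polynomials on $O$ and vanish on $K_0$. Hence they vanish on $K$, that is, $K\subset A$. Now (ii) and (iii) hold. This proves Proposition 5.1.

## 6. OPEN EMBEDDING.

This section proves Theorems 1.2 and 1.3. We keep the setting of §5.

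A *Runge chart* on a bounded open $U\subset M$ is a bounded injective holomorphic map $S:U\to X$ with the following properties.

(1) $dS(x):T_xM\to X$ is invertible, and $\sup_{x\in U}\|dS(x)^{-1}\|<\infty$.

(2) $S^{-1}\in\mathcal P(S(U),Y)$.

(3) $dS\,\theta:U\to\mathrm{GL}(X)$ is null homotopic.

Here $T_xM$ carries the norm of $Y$. The restriction of a Runge chart to an open subset is a Runge chart.

**Proposition 6.1.** *If $L$ contracts in $U$, then $L$ has a Runge chart.*

*Proof.* Take $O,V,K,A,n$ from the definition, and put $X'=\pi_nX$, $X''=\varrho_nX$. We first construct a Runge chart near $K$.

Let $A_1$ be a relatively compact open neighborhood of $K$ in $A$. There are finitely many polynomials $p_i$ with $\max_i|p_i|<1$ on $K$ and $\max_i|p_i|>1$ on the boundary of $A_1$ in $A$. Then $A_0=\{a\in A_1:\max_i|p_i(a)|<1\}$ is a Stein manifold in which $K$ is holomorphically convex. Choose a proper holomorphic embedding $j$ of $A_0$ in a finite dimensional subspace of $X''$. Then $j(K)$ is polynomially convex.

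By (iii), $\omega(a)T_aA$ is the graph of an operator $c(a):X'\to X''$, holomorphic in $a$. Define
$$u(a):X'\to X'',\qquad u(a)\eta'=dj(a)\theta(a)(\eta'+c(a)\eta').$$
These operators are injective and have values in a fixed finite dimensional space. Cartan's Theorem B on $A_0$ gives a holomorphic $v(a):X''\to X'$ with $v(a)u(a)=1$. Extend $c,u,v$ by zero on the other summand of $X=X'\oplus X''$. Each of them then has square zero.

By (iii) again, $(a,w)\mapsto r(a+\theta(a)w)$ maps a neighborhood of $K\times\{0\}$ in $A_0\times X''$ biholomorphically onto a neighborhood of $K$ in $M$. Define $s$ there by
$$s\big(r(a+\theta(a)w)\big)=j(a)+w-v(a)w.$$
For $a\in K$ and $\eta=\eta'+\eta''\in X'\oplus X''$ we compute
$$ds(a)\theta(a)\eta=u\eta'+(1-v)(\eta''-c\eta')=(1-v)(1+u)(1-c)\eta.$$
So $ds\,\theta$ is invertible on $K$, and scaling $c,u,v$ to zero shows that it is null homotopic. Since $s=j$ on $K$, the map $s$ is biholomorphic near $K$, and $s(K)$ is polynomially convex. Applying Proposition 2.2(b) to $s^{-1}$, we see that $s$ is a Runge chart on a neighborhood $W$ of $K$ in $M$.

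By (ii) there is a $T$ with $\varphi_T(L)\subset W$. Let $S=s\circ\varphi_T$ on $L$. Cauchy's estimate bounds $dV$ along all trajectories from $L$. So $(d\varphi_T)^{-1}$ is bounded, and (1) holds. Proposition 3.2(a) gives (2). Finally,
$$dS(x)\theta(x)=\big[(ds\,\theta)(\varphi_T(x))\big]\,\big[\omega(\varphi_T(x))\,d\varphi_T(x)\,\theta(x)\big].$$
The first factor is null homotopic. So is the second, as we see by letting $T$ decrease to $0$. This gives (3) and proves Proposition 6.1.

**Proposition 6.2.** *If $L$ contracts in $U$, and $S_0,S_1$ are Runge charts on $U$, then $S_0\sim S_1$ on $L$.*

*Proof.* Take $O,V,K$ from the definition, and let $\varepsilon>0$ be a lower bound for the distance in (ii). We first show that every Runge chart $S$ on $U$ satisfies
$$S\sim S\circ\varphi_T\quad\text{on }L,\qquad T\ge0.\tag{6.1}$$

Let $O_1=\{y:\operatorname{dist}(y,Y\setminus O)>\varepsilon/2\}$. The set $O_*=S(M\cap O_1)$ is bounded and open in $X$. By (i) and Cauchy's estimate, $d(S\circ r)V\in\mathcal P(O_1,X)$. By (2) the field
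$$V_*=\big(d(S\circ r)V\big)\circ S^{-1}$$
belongs to $\mathcal P(O_*,X)$. Its trajectories from $S(L)$ are the curves $S(\varphi_t(x))$.

Let $\Lambda$ be the bound in (1), and let $x_0=\varphi_t(x)$ with $x\in L$. A segment that starts at $S(x_0)$ and is shorter than $\varepsilon/(2\Lambda)$ lifts under $S$ to a curve in $M\cap B(x_0,\varepsilon/2)\subset O_1$. Indeed, a partial lift is $\Lambda$-Lipschitz in the arc length of the segment. It thus has an endpoint in this ball and in the closed set $M$, from which it can be continued. Hence the trajectories of $V_*$ stay at distance at least $\varepsilon/(2\Lambda)$ from $X\setminus O_*$. Proposition 3.2(b) now gives (6.1).

By (i), (2), and Proposition 2.1(c), both $S_0(K)$ and $S_1(K)$ are polynomially convex. By (3) the differential of $S_1\circ S_0^{-1}$ is null homotopic. Theorem 1.4, in the form proved in §4, gives $S_0\sim S_1$ on a neighborhood $W$ of $K$ in $M$. Choose $T$ with $\varphi_T(L)\subset W$. Then on $L$ we have
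$$S_0\sim S_0\circ\varphi_T\sim S_1\circ\varphi_T\sim S_1.$$
This proves Proposition 6.2.

*Proof of Theorem 1.2.* Clearly (c) implies (b), and (b) implies (a). Assume (a), and realize $M$ as in §5.

Apply Proposition 5.1 to $\alpha=1/2$ to get $\beta$, and then to $\beta$ to get $\beta'$. For $N\ge1$ put
$$U_N=M_N\langle\beta,N+3\rangle,\qquad L_N=M_N\langle\beta',N\rangle.$$
Both sequences increase and exhaust $M$. The set $U_N$ contracts in $M_N\langle\alpha,N+6\rangle$, so it has a Runge chart $S_N$ by Proposition 6.1. The set $L_N$ contracts in $U_N$, so $S_{N+1}\sim S_N$ on $L_N$ by Proposition 6.2.

We choose maps $F_N=\Phi_N\circ S_N$ with $\Phi_N\in\mathcal G$ by induction, starting from $F_1=S_1$. Any such $F_N$ satisfies (1) and (2). So there are a polynomial $p_N:X\to Y$ and an $\eta_N>0$ such that for $x\in L_N$ and $\xi\in X$
$$\eta_N\|dF_N(x)^{-1}\|<\frac1N,\qquad\|p_N(\xi)-x\|<\frac1N\ \text{ if }\ \|\xi-F_N(x)\|\le\eta_N.\tag{6.2}$$
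Since $S_{N+1}\sim F_N$ on $L_N$, we can choose $\Phi_{N+1}$ so that
$$\|F_{N+1}-F_N\|_{L_N}<2^{-N}\min\{\eta_1,\dots,\eta_N\}.$$
Then $F_N$ converges locally uniformly to a holomorphic $F:M\to X$, and $\|F-F_N\|_{L_N}\le\eta_N$.

By (6.2),
$$\|p_N\circ F-\mathrm{id}\|_{L_N}\le1/N.\tag{6.3}$$
Hence $F$ is injective. Each $x\in M$ has a coordinate ball contained in $L_N$ for all large $N$. Cauchy's estimate there gives $\|dF(x)-dF_N(x)\|\le\Lambda_x\eta_N$, with $\Lambda_x$ independent of $N$. By (6.2),
$$\|dF(x)\,dF_N(x)^{-1}-1\|\le\Lambda_x/N.$$
Taking $N$ large shows that $dF(x)$ is invertible. Thus $F$ is biholomorphic onto the open set $F(M)$.

Finally, let $K\subset M$ be compact. Proposition 2.1(b), applied to $\|q\|$, shows that $\widehat K\subset M$. Proposition 2.2(b), applied to $F\circ r$, gives $F\in\mathcal P(\widehat K,X)$. By (6.3) we have $F^{-1}\in\mathcal P(F(\widehat K),Y)$. So $F(\widehat K)$ is polynomially convex by Proposition 2.1(c), and $\widehat{F(K)}\subset F(\widehat K)\subset F(M)$. This proves Theorem 1.2.

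*Proof of Theorem 1.3.* Each of the listed spaces has a Schauder basis and is isomorphic to its square. Its general linear group is contractible; see [K] and [Mi]. Hence $TM$ is continuously trivial, and Theorem 1.2 applies. Submanifolds of open subsets of $\ell_2$ are split, so the last assertion follows from [Z]. This proves Theorem 1.3.

## 7. APPLICATIONS.

We record some consequences. The first shows that the embedding in Theorem 1.3 is unique up to limits of automorphisms.

**Theorem 7.1.** *Let $X$ be as in Theorem 1.3, and let $g:\Omega_0\to\Omega_1$ be a biholomorphism between polynomially convex open subsets of $X$. Every compact $K\subset\Omega_0$ has a neighborhood on which $g$ is a uniform limit of holomorphic automorphisms of $X$.*

*Proof.* We may assume that $K=\widehat K$. The map $g$ is holomorphic near $K$, and $g^{-1}$ is holomorphic near $\widehat{g(K)}$. By Propositions 2.2(b) and 2.1(c), $g(K)$ is polynomially convex. As $\mathrm{GL}(X)$ is contractible, Theorem 1.4 applies. This proves Theorem 7.1.

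Results about pseudoconvex open sets that are stated in linear coordinates now pass to Stein manifolds. For example, the diagonal of $M\times M$ becomes a linear section, and Hefer's lemma follows.

**Theorem 7.2.** *Let $M$ and $X$ be as in Theorem 1.3, and let $F:M\to X$ be the embedding given there.*

(a) *For every $k\ge1$ there is a holomorphic submersion $M\to\mathbb C^k$. In particular, $M$ has a holomorphic function without critical points.*

(b) *If $Z$ is a Banach space and a holomorphic $f:M\times M\to Z$ vanishes on the diagonal, then there is a holomorphic $g:M\times M\to\mathrm{Hom}(X,Z)$ with $f(x,y)=g(x,y)(F(x)-F(y))$.*

*Proof.* For (a) take $\pi_k\circ F$. For (b) apply [P1, Thm. 5.2], which is the same statement for a pseudoconvex open subset of $X$ and the identity map, to $F(M)$. Its domination hypothesis holds by Theorem 1.1(a). This proves Theorem 7.2.

Loop spaces provide natural examples.

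**Theorem 7.3.** *Let $S$ be a connected Stein manifold of finite positive dimension, for instance $\mathrm{SL}_n(\mathbb C)$ with $n\ge2$. The Sobolev loop space $W^{1,2}(\mathbb T,S)$ is biholomorphic to a polynomially convex open subset of $\ell_2$.*

*Proof.* Embed $S$ properly in $\mathbb C^k$, where it is a holomorphic retract of a neighborhood. The loop space is then closed in the Hilbert space $W^{1,2}(\mathbb T,\mathbb C^k)$, and it is a holomorphic retract of an open subset. A holomorphic retract is a split submanifold [C]. The tangent spaces are infinite dimensional separable Hilbert spaces, so Theorem 1.3 applies. This proves Theorem 7.3.

The hypothesis $X\cong X\oplus X$ was used only in Proposition 3.1. We do not know whether Theorem 1.2 holds without it.
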